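\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,booktabs}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\vu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\vz}{{\mathbf z}}
\newcommand{\va}{{\mathbf a}}
\newcommand{\vc}{{\mathbf c}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\detr}{\operatorname{det}_r}
\newcommand{\minroot}{\operatorname{minroot}}
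\newcommand{\maxroot}{\operatorname{maxroot}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal number of parts in Weaver's problem]{The optimal number of parts in Weaver's ${\rm KS}_r$ problem, up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weaver's ${\rm KS}_r$ problem asks for a partition of a Parseval frame, whose vectors have squared norm at most $\varepsilon$, into few parts with Bessel bound at most $\lambda$. We show that the optimal number of parts is
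\[
\big(\sqrt{\lambda(1-\varepsilon)}-\sqrt{\varepsilon(1-\lambda)}\big)^{-2}+O(1),
\]
where the error is bounded by one absolute constant for all $0<\varepsilon<\lambda<1$. In particular, every Bessel sequence of unit vectors with bound $B$ is a union of $B+O(1)$ Riesz sequences. At least $B$ are needed in general, and the best previous bound in the Feichtinger conjecture was about $2B$. The proof replaces the usual barrier argument by a continuous deformation of a stable polynomial. Along this deformation the loss in the barrier function is essentially a variance, and we show that its integral is bounded.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Kadison-Singer problem}

In 1959 Kadison and Singer \cite{KS} asked whether pure states of the diagonal algebra extend uniquely to $\mathcal B(\ell^2)$. Weaver \cite{Weaver} reformulated the question as a discrepancy problem for frames. Another equivalent form is the Feichtinger conjecture, which says that a Bessel sequence of unit vectors is a finite union of Riesz sequences (see \cite{CCLV,Cas}). The quantitative version of Weaver's problem is the following.

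\begin{problem}\label{prob}
For $0<\varepsilon<\lambda<1$, find the least integer $r=R(\varepsilon,\lambda)$ with the following property. Whenever $\bX_1,\ldots,\bX_m\in\CC^{d\times d}$ are positive semidefinite matrices of rank at most one with
\begin{equation}\label{eq:hyp}
\sum_{i=1}^m\bX_i\preceq\bI\qquad\text{and}\qquad \tr(\bX_i)\le\varepsilon\quad\text{for all $i$},
\end{equation}
there is a partition $S_1\cup\cdots\cup S_r=[m]:=\{1,\ldots,m\}$ such that $\|\sum_{i\in S_j}\bX_i\|\le\lambda$ for all $j\in[r]$.
\end{problem}

Marcus, Spielman and Srivastava solved the Kadison-Singer problem by showing that $R(\varepsilon,\lambda)$ is finite.

\begin{theorem}[{\cite[Corollary 1.5]{MSS}}]\label{th:mss}
Let $\bX_1,\ldots,\bX_m$ be as in Problem \ref{prob}. For every positive integer $r$ there is a partition $S_1\cup\cdots\cup S_r=[m]$ such that $\|\sum_{i\in S_j}\bX_i\|\le(\sqrt\varepsilon+1/\sqrt r)^2$ for all $j\in[r]$.
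\end{theorem}

How far the number of parts can be reduced was among the first questions raised after this theorem; see \cite[Problem 8.2]{Cas} and the introduction of \cite{BCMS}.

\subsection{Related work}

\subsubsection{Bounds in Weaver's problem}
Theorem \ref{th:mss} was sharpened by Bownik, Casazza, Marcus and Speegle \cite{BCMS} for $r=2$, and by Leake and Ravichandran \cite{LR} for all $r$. For $\varepsilon\le(1-1/r)^2$ the resulting bound is
\begin{equation}\label{eq:LR}
\frac1r\Big(\sqrt{1-\frac{r\varepsilon}{r-1}}+\sqrt{r\varepsilon}\Big)^2 .
\end{equation}
Br\"and\'en \cite{Branden} and Xu, Xu and Zhu \cite{XXZ} obtained bounds for matrices of higher rank, and in rank one the bound of \cite{XXZ} is \eqref{eq:LR}. Recently, polynomial-time algorithms have been found for Weaver's problem \cite{EJ,JSS,Kat}.

The natural target for these improvements is the function
\begin{equation}\label{eq:Lambda}
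\Lambda(\varepsilon,\rho):=\bigg(\sqrt{\varepsilon\Big(1-\frac1\rho\Big)}+\sqrt{\frac{1-\varepsilon}{\rho}}\bigg)^2,\qquad \rho\ge\frac1{1-\varepsilon}.
\end{equation}
It is the upper edge of the limiting spectrum of a random projection of relative rank $\varepsilon$, compressed to a fraction $1/\rho$ of the coordinates \cite{Wachter}. Ravichandran \cite{Rav} proved that a \emph{single} subset of size $m/\rho$ with this bound always exists, and $\Lambda(\varepsilon,r)$ was proposed in \cite{LR} as a replacement for \eqref{eq:LR}.

\subsubsection{Bounds in the Feichtinger conjecture}
A Bessel sequence of unit vectors with bound $B$ corresponds to $\varepsilon=1-1/B$, and a partition into Riesz sequences corresponds to a bound $\lambda<1$. By the Rado-Horn theorem such a sequence is a union of $\lceil B\rceil$ linearly independent sets \cite{CCLV}. Repeating an orthonormal basis shows that $\lfloor B\rfloor$ sets may be needed. Linear independence does not give Riesz bounds: for $B=2$, two parts do not suffice with uniform bounds \cite{CFMT}. In \cite{BCMS} it was shown that $O(B)$ Riesz sequences suffice, and \eqref{eq:LR} reduces this to about $2B$.

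\subsection{Our contribution}

We prove that the bound \eqref{eq:Lambda} is attained as soon as a bounded number of additional parts is allowed.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $0<\varepsilon<1$, let $\rho\ge1/(1-\varepsilon)$ be real, and let $r\ge\rho+C$ be an integer. If $\bX_1,\ldots,\bX_m\in\CC^{d\times d}$ are positive semidefinite matrices of rank at most one satisfying \eqref{eq:hyp}, then there is a partition $S_1\cup\cdots\cup S_r=[m]$ such that
\[
\bigg\|\sum_{i\in S_j}\bX_i\bigg\|\le\Lambda(\varepsilon,\rho)\qquad\text{for all $j\in[r]$}.
\]
\end{theorem}

If $\varepsilon=\sin^2\alpha$ and $1/\rho=\sin^2\beta$ with acute $\alpha,\beta$, then $\alpha+\beta\le\pi/2$ and $\Lambda(\varepsilon,\rho)=\sin^2(\alpha+\beta)$. Hence $\Lambda$ is strictly decreasing in $\rho$, and
\begin{equation}\label{eq:theta}
\theta(B,\rho):=\frac{(\sqrt{\rho-1}-\sqrt{B-1})^2}{\rho}=B\big(1-\Lambda(1-1/B,\rho)\big)\qquad(\rho\ge B).
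\end{equation}
Together with the standard example of a random projection, Theorem \ref{th:main} solves Problem \ref{prob} up to an additive constant.

\begin{corollary}\label{cor:R}
For $0<\varepsilon<\lambda<1$ set $\rho(\varepsilon,\lambda):=\big(\sqrt{\lambda(1-\varepsilon)}-\sqrt{\varepsilon(1-\lambda)}\big)^{-2}$. Then
\[
\rho(\varepsilon,\lambda)\le R(\varepsilon,\lambda)\le\rho(\varepsilon,\lambda)+C+1 .
\]
\end{corollary}

\begin{proof}
The number $\rho(\varepsilon,\lambda)$ solves $\Lambda(\varepsilon,\rho)=\lambda$, so the upper bound is Theorem \ref{th:main}.

Let $r<\rho(\varepsilon,\lambda)$ be a positive integer. Choose $\varepsilon'<\varepsilon$ with $r<\rho(\varepsilon',\lambda)$ and $r\ne1/(1-\varepsilon')$. Let $\bQ$ be a Haar distributed projection of rank $\lfloor\varepsilon'm\rfloor$ in $\CC^m$, and put $\bX_i=\bQ\mathbf e_i\mathbf e_i^*\bQ$. Then \eqref{eq:hyp} holds with probability tending to one as $m\to\infty$. Moreover $\|\sum_{i\in S}\bX_i\|$ is the norm of the principal submatrix $\bQ(S)$. It suffices to show that, with probability tending to one, $\|\bQ(S)\|>\lambda$ for all $S$ of size $\lceil m/r\rceil$.

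If $r<1/(1-\varepsilon')$, a dimension count gives $\|\bQ(S)\|=1$ for large $m$. Otherwise fix $S$. The limiting spectral distribution of $\bQ(S)$ has upper edge $\Lambda(\varepsilon',r)>\lambda$ \cite{Wachter}, so $\mathbb E\tr(\bQ(S)-\lambda\bI)_+\ge cm$ for some $c>0$ and all large $m$. This trace is a $2\sqrt m$-Lipschitz function on the unitary group. By concentration \cite[Chapter 5]{Meckes} it vanishes with probability at most $e^{-c'm^2}$, where $c'>0$. A union bound over the at most $2^m$ sets $S$ completes the proof.
\end{proof}

The second consequence determines the number of Riesz sequences in the Feichtinger conjecture, again up to an additive constant.

\begin{corollary}\label{cor:F}
Let $\{\vv_i\}_{i\in I}$ be a Bessel sequence of unit vectors in a Hilbert space, with bound $B>1$. For every integer $r>B+C$ there is a partition $S_1\cup\cdots\cup S_r=I$ such that each $\{\vv_i\}_{i\in S_j}$ is a Riesz sequence with lower bound $\theta(B,r-C)>0$.
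\end{corollary}

\begin{proof}
Suppose first that $I$ is finite, and let $\bG$ be the Gram matrix. Then $\bA=\bI-\bG/B$ satisfies $0\preceq\bA\preceq\bI$ and has diagonal $1-1/B$. Write $\bA$ as the Gram matrix of vectors $\vu_i$, and apply Theorem \ref{th:main} to $\bX_i=\vu_i\vu_i^*$ with $\rho=r-C$. By \eqref{eq:theta}, the resulting partition satisfies $\bG(S_j)\succeq\theta(B,\rho)\bI$. The infinite case follows from the compactness of $[r]^I$.
\end{proof}

Table \ref{tab} compares the known results.

\begin{table}[ht]
\caption{The number of parts that yields some bound $\lambda<1$, where $B=1/(1-\varepsilon)$}\label{tab}
\begin{tabular}{@{}ll@{}}
\toprule
Number of parts & Source\\ \midrule
$r>(B+\sqrt{B(B-1)})^2$ suffices & \cite{MSS}\\
$r=O(B)$ suffices & \cite{BCMS}\\
$r>B+\sqrt{B(B-1)}$ suffices & \cite{LR,XXZ}\\
$r>B+C$ suffices & Theorem \ref{th:main}\\ \midrule
$r>B$ is necessary & random projections\\ \bottomrule
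\end{tabular}
\end{table}

\begin{remark}
The constant $C$ is effective, but we do not compute it, and we make no claim about its best value. In particular, Theorem \ref{th:main} does not improve \eqref{eq:LR} for small $r$. Our results concern matrices of rank one.
\end{remark}

\subsection{Our techniques}

As in \cite{LR}, we work with the following polynomial, which is a mixed determinant in the sense of \cite{BB}.

\begin{definition}[\cite{LR}]
For $\bZ\in\CC^{m\times m}$ put
\[
\detr[\bZ]:=\sum_{(S_1,\ldots,S_r)}\ \prod_{j=1}^r\det[\bZ(S_j)],
\]
where the sum runs over the $r^m$ ordered partitions of $[m]$ into $r$ possibly empty sets. The \emph{$r$-characteristic polynomial} of $\bZ$ is $\chi_r[\bZ](x):=\detr[x\bI-\bZ]$.
\end{definition}

The method of interlacing families reduces Theorem \ref{th:main} to the next estimate.

\begin{theorem}\label{th:root}
There is an absolute constant $C$ such that the following holds. Let $\bG\in\CC^{m\times m}$ have unit diagonal and satisfy $0\preceq\bG\preceq B\bI$. If $\rho\ge B$ and $r\ge\rho+C$ is an integer, then $\minroot\chi_r[\bG]\ge\theta(B,\rho)$.
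\end{theorem}

When $\rho\ge4B$, this follows from the barrier argument of \cite{LR} after one small change. The difficulty lies in the range where $\rho$ is close to $B$. There we use a barrier function with a matrix variable.

\begin{definition}\label{def:F}
Let $\vv_1,\ldots,\vv_m\in\CC^d$ be unit vectors and put $\Pi_k=\vv_k\vv_k^*$. Let $D_k$ be the derivative with respect to $\bH\in\CC^{d\times d}$ in the direction $\Pi_k$. For $\vz\in\CC^m$ and a unit vector $\vu\in\CC^d$ define
\[
F(\bH,\vz):=\prod_{k=1}^m(z_k+D_k)\det[\bH]^r,\qquad
\Phi_\vu(\bH,\vz):=\frac{d}{d\sigma}\Big|_{\sigma=0}\log F(\bH+\sigma\vu\vu^*,\vz).
\]
\end{definition}

The main step of the paper is to show that $\Phi_\vu$ is almost constant along an explicit path.

\begin{theorem}\label{th:barrier}
There are absolute constants $K$ and $b_0$ such that the following holds. Let $B\ge2$ and $b\ge b_0$ be integers, let $r=B+b$, and assume that $\sum_k\Pi_k=B\bI$. For $0<s<1$ put $\tau=b+sB$ and $z=s/(1-s)$. Then, for every unit vector $\vu$,
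\[
|\Phi_\vu(\tau\bI,z\one)-1|\le K/\tau .
\]
\end{theorem}

At $s=1$ no derivative has been applied, and at $s=0$ all of them have. As a function of $t=\log\tau$, the error $\delta=\tau(\Phi_\vu-1)$ satisfies approximately the backward equation of a Markov chain on the unit sphere, with a bounded source term. Estimating the source by its maximum would cost a factor $\log r$. We show instead that the source is a variance, up to terms that telescope, and that the integral of this variance is controlled by the quadratic variation of a bounded martingale. The proof expresses this through explicit correction terms and a maximum principle, so the chain itself is never needed. A second deformation, into the region $z<0$, then locates the smallest root.

\subsection{Organization}
Section \ref{s:pre} collects notation and known facts. Section \ref{s:formula} relates $F$ to the $r$-characteristic polynomial and gives the basic properties of $\Phi_\vu$. Theorems \ref{th:barrier}, \ref{th:root} and \ref{th:main} are proved in Sections \ref{s:barrier}, \ref{s:root} and \ref{s:main}, respectively.

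\section{Preliminaries}\label{s:pre}

\subsection{Notations}
The norm of a matrix is its operator norm, $\bZ(S)$ is the principal submatrix of $\bZ$ indexed by $S$, and $\one=(1,\ldots,1)$. We write $\re\bZ=(\bZ+\bZ^*)/2$ and $\im\bZ=(\bZ-\bZ^*)/(2i)$. The derivative in a direction $\bW$ is denoted by $\partial_\bW$. Constants implicit in $O(\cdot)$ are absolute.

\subsection{Interlacing families}
We use interlacing families only through the following statement.

\begin{lemma}[\cite{LR}]\label{lem:inter}
If $\bA\in\CC^{m\times m}$ is Hermitian, then $\chi_r[\bA]$ is real-rooted, and there is a partition $S_1\cup\cdots\cup S_r=[m]$ such that $\bA(S_j)\preceq(\maxroot\chi_r[\bA])\,\bI$ for all $j$.
\end{lemma}

\subsection{Real stable polynomials}
A real polynomial is \emph{real stable} if it does not vanish when all its variables lie in the open upper half-plane. We need the analogous notion for a matrix variable. Suppose that a polynomial $p$ on $\CC^{d\times d}$ has no zeros in $\{\im\bH\succ0\}$, and let $\bY\succeq0$. If $\im\bH\succ0$, the zeros of $\sigma\mapsto p(\bH+\sigma\bY)$ lie in the lower half-plane. Hence
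\begin{equation}\label{eq:im}
\im\frac{\partial_\bY p}{p}(\bH)\le0\qquad\text{whenever }\im\bH\succ0 .
\end{equation}
It follows that $(z+\partial_\bY)p$ has no zeros in $\{\im\bH\succ0\}$ if $\im z<0$. By Hurwitz's theorem the same is true for real $z$, unless this polynomial is identically zero. We use \eqref{eq:im} together with the following classical fact, which is read off from the behaviour at the poles.

\begin{lemma}\label{lem:pick}
Let $f$ be a real rational function with $\im f(y)\le0$ for $\im y>0$. Then $f(y)=a-w_0y+\sum_{l\ge1}w_l/(y-y_l)$ with $a,y_l\in\R$ and $w_0,w_l\ge0$.
\end{lemma}

A point $\va\in\R^m$ is \emph{above the roots} of a real stable polynomial $p$ if $p$ has no zeros in $\va+\R_{\ge0}^m$. On the set of such points, $\partial_{x_i}p/p$ is nonincreasing in each variable \cite{MSS}. The next lemma is taken from \cite[Lemma 17]{Tao} and \cite[Propositions 9 and 10]{LR}; see also \cite[Section 4]{XXZ}.

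\begin{lemma}\label{lem:LR}
Let $p$ be real stable and of degree $r\ge2$ in $x_k$, and let $\va$ be above its roots. Let $\xi$ be the smallest root of $x_k\mapsto p(a_1,\ldots,x_k,\ldots,a_m)$.
\begin{enumerate}[{\rm (i)}]
\item The root $\xi$ does not increase when the coordinates $a_i$, $i\ne k$, increase.
\item Suppose that
\[
\Delta\le\frac{(r-1)^2}{r}\Big(\frac{\partial_{x_k}p}{p}(\va)-\frac1{a_k-\xi}\Big)^{-1}.
\]
Then $\va-\Delta\mathbf e_k$ is above the roots of $\tilde p=\partial_{x_k}^{r-1}p$, and for $i\ne k$ we have $(\partial_{x_i}\tilde p/\tilde p)(\va-\Delta\mathbf e_k)\le(\partial_{x_i}p/p)(\va)$.
\end{enumerate}
\end{lemma}

\subsection{The $r$-characteristic polynomial}
Leibniz's rule gives (see \cite{LR} and \cite[Section 3]{XXZ})
\begin{equation}\label{eq:diff}
\prod_{k=1}^m\partial_{x_k}^{r-1}\det[\bZ+\diag(\mathbf x)]^r=((r-1)!)^m\detr[\bZ+\diag(\mathbf x)].
\end{equation}
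From the definition, $\detr[\bZ]$ is affine in the $k$-th diagonal entry of $\bZ$, with slope $r\detr[\bZ([m]\setminus\{k\})]$. It is positive when $\bZ\succ0$.

\begin{lemma}\label{lem:cone}
Let $\bG$ be Hermitian, let $x<\minroot\chi_r[\bG]$, and let $\bZ\succeq\bG-x\bI$. Then $\detr[\bZ]>0$ and $\detr[\bZ([m]\setminus\{k\})]>0$ for all $k$. In particular, passing to a principal submatrix does not decrease the smallest root of $\chi_r$.
\end{lemma}

\begin{proof}
By \eqref{eq:diff} and the remarks after \eqref{eq:im}, $\detr$ has no zeros in $\{\im\bZ\succ0\}$. So it is hyperbolic with respect to $\bI$ on the space of Hermitian matrices. Its open hyperbolicity cone $\{\bZ:\minroot\chi_r[\bZ]>0\}$ is convex \cite{Garding}, and it contains $\bG-x\bI$ and all positive definite matrices. Hence it contains $\bZ$, and $\detr[\bZ]>0$.

By \eqref{eq:im}, Lemma \ref{lem:pick} applies to
\[
y\mapsto r\detr[(\bZ+y\bI)([m]\setminus\{k\})]\big/\detr[\bZ+y\bI].
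\]
This function is asymptotic to $1/y$ at infinity and its poles are negative. So it is positive at $y=0$.
\end{proof}

\section{A matrix formula for $r$-characteristic polynomials}\label{s:formula}

We keep the notation of Definition \ref{def:F}. Put $\bU=[\vv_1,\ldots,\vv_m]$, $\Phi_k=\Phi_{\vv_k}$ and $F_k=\partial F/\partial z_k$. Thus $F_k$ is the polynomial $F$ of the system without $\vv_k$.

\begin{prop}\label{prop:formula}
If $\bH$ is invertible, then
\begin{equation}\label{eq:formula}
F(\bH,\vz)=\det[\bH]^r\,\detr\Big[\bU^*\bH^{-1}\bU+\frac1r\diag(\vz)\Big].
\end{equation}
\end{prop}

\begin{proof}
Let $\bZ=\bU^*\bH^{-1}\bU$. Since $\det[\bH+\sum_k\sigma_k\Pi_k]=\det[\bH]\det[\bI+\diag(\sigma_k)\bZ]$, we have $\prod_{k\in S}D_k\det[\bH]=\det[\bH]\det[\bZ(S)]$. Leibniz's rule then gives $\prod_{k\in S}D_k\det[\bH]^r=\det[\bH]^r\detr[\bZ(S)]$. Multiply by $\prod_{k\notin S}z_k$ and sum over $S$. The result is the expansion of the right side of \eqref{eq:formula} in the variables $z_k$.
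\end{proof}

By the remarks after \eqref{eq:im}, we have $F\neq0$, $F_k\ne0$ and $\im\Phi_\vu\le0$ whenever $\im\bH\succ0$ and all $\im z_i<0$. We also have the homogeneity relations
\begin{equation}\label{eq:hom}
F(y\bH,\vz/y)=y^{rd-m}F(\bH,\vz),\qquad \Phi_\vu(y\bH,\vz/y)=y^{-1}\Phi_\vu(\bH,\vz).
\end{equation}
Taking $y=i$, we obtain
\begin{equation}\label{eq:re}
F\neq0,\quad F_k\ne0,\quad\re\Phi_\vu\ge0\qquad\text{if $\re\bH\succ0$ and all $\re z_i>0$}.
\end{equation}

\subsection{Dependence on all variables}
Fix $\tau,z>0$. For $\bX\in\CC^{d\times d}$ and $\vc\in\CC^m$ put $\|(\bX,\vc)\|=\max(\|\bX\|,\|\vc\|_\infty)$, and call $(\bX,\vc)$ \emph{real} if $\bX$ is Hermitian and $\vc\in\R^m$. Define
\begin{equation}\label{eq:g}
g_\vu(\bX,\vc):=\Phi_\vu\Big(\tau(\bI+\bX),\Big(\frac z{1+c_1},\ldots,\frac z{1+c_m}\Big)\Big).
\end{equation}
Define a linear form $h$ and a symmetric bilinear form $T$ by the Taylor expansion
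\begin{equation}\label{eq:taylor}
g_\vu(\bX,0)=g_\vu(0)-h_\bX(\vu)+T_{\bX,\bX}(\vu)+\cdots.
\end{equation}
In subscripts we abbreviate $\Pi_k$ and $\vv_k$ to $k$; for example $h_k=h_{\Pi_k}$ and $g_k=g_{\vv_k}$. The symmetry of the Hessian of $\log F$ gives
\begin{equation}\label{eq:sym}
h_k(\vu)=h_{\vu\vu^*}(\vv_k).
\end{equation}

\begin{lemma}\label{lem:global}
The function $g_\vu$ is holomorphic on the open unit ball, and the following hold.
\begin{enumerate}[{\rm (i)}]
\item On the ball of radius $1/2$ we have $g_\vu(0)/3\le|g_\vu|\le3g_\vu(0)$.
\item For real $\bW$ we have $g_\vu(0)\,\partial_\bW^2g_\vu(0)\ge2(\partial_\bW g_\vu(0))^2$.
\item If $\bX\succeq0$, then $h_\bX\ge0$.
\item If $\bX$ is Hermitian, then $0\le T_{\bX,\bX}\le h_{\bX^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:re}, $g_\vu$ is holomorphic with nonnegative real part on the unit ball. The Schwarz lemma on complex lines through the origin gives (i).

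Let $\bW=(\bX,\vc)$ be real. By \eqref{eq:hom},
\[
y^{-1}g_\vu(\bW/y)=\Phi_\vu\big(\tau(y\bI+\bX),(z/(y+c_k))_{k}\big).
\]
This function of $y$ satisfies the hypothesis of Lemma \ref{lem:pick} and vanishes at infinity. Therefore $g_\vu(\sigma\bW)=\sum_lw_l/(1+\sigma\lambda_l)$ with $w_l>0$ and $\lambda_l\in\R$. The Cauchy-Schwarz inequality gives (ii), and the first inequality in (iv) is immediate. If $\bW=(\bX,0)$ with $\bX\succeq0$, then by \eqref{eq:re} there is no pole with $\sigma>0$. So all $\lambda_l\ge0$, which proves (iii).

Finally, consider
\[
y\,\Phi_\vu\big(\tau(\bI-\bX/y)^{-1},z\one\big)=\Phi_\vu\big(\tau(y\bI-\bX)^{-1},yz\one\big).
\]
For $\im y<0$, the matrix argument on the right has positive definite imaginary part and $\im(yz)<0$, so the value has nonpositive imaginary part. Thus Lemma \ref{lem:pick} applies to the negative of this function. With $\sigma=1/y$ we get
\[
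\Phi_\vu\big(\tau(\bI-\sigma\bX)^{-1},z\one\big)=w_0-a\sigma-\sum_{l\ge1}\frac{w_l\sigma^2}{1-\sigma y_l}.
\]
The coefficient of $\sigma^2$ is $T_{\bX,\bX}-h_{\bX^2}$ on the left, and it is nonpositive on the right.
\end{proof}

\subsection{Dependence on one vector}
The next lemma compares the derivatives in $z_k$ and in the direction $\Pi_k$. It is a variant of the computation underlying the barrier method of \cite{MSS,Tao}.

\begin{lemma}\label{lem:local}
Let $\bH$ be Hermitian, let $\vz\in\R^m$, and assume that $F$ and $F_k$ do not vanish at $(\bH,\vz)$. Then $F_k(\bH+\sigma\Pi_k,\vz)=F_k(\bH,\vz)\prod_l(1+\sigma\lambda_l)$ with real $\lambda_l$. Put
\[
\omega=F/F_k=z_k+\sum_l\lambda_l,\qquad E=\sum_l\lambda_l^2 .
\]
For each $\vu$ there is a nonnegative measure on $\{0\}\cup\{\lambda_l\}$, with mass $A$ and first moment $A'$, such that
\begin{equation}\label{eq:local}
z_k+\Phi_k=\omega-\frac E\omega,\qquad\frac{\partial\Phi_\vu}{\partial z_k}=\frac A{\omega^2},\qquad-D_k\Phi_\vu=A-\frac{2A'}\omega+\frac{AE}{\omega^2}.
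\end{equation}
Assume in addition that all $z_i>0$, that $\bH\succeq(\tau/2)\bI$ with $\tau\ge1$, and that $\Phi_k\ge1/6$. Then $\omega\ge1/6$, $A'=O(A/\tau)$, $E=O(\omega/\tau)$, and
\begin{equation}\label{eq:local2}
D_k^2\Phi_\vu=2A'+O(A/\tau^2),\qquad-D_k\Phi_k=E+O(1/\tau^2).
\end{equation}
\end{lemma}

\begin{proof}
The polynomial $F_k(\cdot,\vz)$ has no zeros in $\{\im\bH\succ0\}$, so the $\lambda_l$ are real by Hurwitz's theorem. Let $\gamma(\sigma)$ be the value of $\partial_{\vu\vu^*}F_k/F_k$ at $\bH+\sigma\Pi_k$. By \eqref{eq:im} and continuity, Lemma \ref{lem:pick} applies to $\gamma$. Hence
\[
-\gamma'(\sigma)=\int\frac{d\nu(\lambda)}{(1+\sigma\lambda)^2}
\]
for a nonnegative measure $\nu$ on $\{0\}\cup\{\lambda_l\}$. Thus $\gamma'(0)=-A$ and $\gamma''(0)=2A'$.

Since $F=F_k\cdot(z_k+D_k\log F_k)$, on the line $\bH+\sigma\Pi_k$ we have
\[
\Phi_\vu=\gamma+\frac{\gamma'}{\omega(\sigma)},\qquad z_k+\Phi_k=\omega(\sigma)+\frac{\omega'(\sigma)}{\omega(\sigma)},\qquad \omega(\sigma):=z_k+\sum_l\frac{\lambda_l}{1+\sigma\lambda_l}.
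\]
Neither $\gamma$ nor the $\lambda_l$ depend on $z_k$, and $\omega'(0)=-E$. Differentiation gives \eqref{eq:local}.

Under the additional assumptions, \eqref{eq:re} shows that $F_k$ does not vanish for $\sigma>-\tau/2$. So $0\le\lambda_l\le2/\tau$. Then $\omega>0$, and $\omega\ge\Phi_k$ by \eqref{eq:local}. At $\sigma=0$ we have
\[
\gamma''=O(A/\tau),\quad\gamma'''=O(A/\tau^2),\quad\omega'=O(\omega/\tau),\quad\omega''=O(\omega/\tau^2).
\]
Differentiating the formula for $\Phi_\vu$ twice and the formula for $\Phi_k$ once gives \eqref{eq:local2}.
\end{proof}

\section{Proof of Theorem \ref{th:barrier}}\label{s:barrier}

Throughout this section $\sum_k\Pi_k=B\bI$, $r=B+b$, $\tau=b+sB$ and $z=s/(1-s)$. We assume that $b$ exceeds a suitable absolute constant. No implicit constant depends on $b$. We use $t=\log\tau\in(\log b,\log r)$ as the parameter, so that $g$, $h$ and $T$ in \eqref{eq:g} and \eqref{eq:taylor} depend on $t$. Put
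\[
\delta(\vu):=\tau(g_\vu(0)-1),\qquad N(t):=1+\max_\vu|\delta(\vu)|.
\]
We must show that $N=O(1)$. As $s\to1$ we have $z^{-m}F(\bH,z\one)\to\det[\bH]^r$ and $\tau\to r$, so $N\to1$. Until the last step of the proof we consider only values of $t$ for which
\begin{equation}\label{eq:boot}
N(t)\le\sqrt\tau .
\end{equation}
Then $|g_\vu(0)-1|\le\tau^{-1/2}\le1/2$. By Lemma \ref{lem:global}(i) we have $1/6\le|g_\vu|\le9/2$ on the ball of radius $1/2$. By Cauchy's estimates, all derivatives of $g_\vu$ of bounded order, in directions of norm $O(1)$, are $O(1)$ on the ball of radius $1/3$.

All errors will be measured by
\[
\eta(t):=(\tau/r)^{1/6}+(b/\tau)^{1/6}\le2 .
\]
Since $s\le\tau/r$, we have
\begin{equation}\label{eq:eta}
\max\big(s,\ b/\tau,\ \tau^{-1/2}\big)\le\eta^3,\qquad\int_{\log b}^{\log r}\eta\,dt\le12 .
\end{equation}
We write $f_1\approx f_2$ if $f_1-f_2=O(\eta)$ uniformly in $\vu$.

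Write $\av{a_k}:=B^{-1}\sum_{k}a_k$. Then $\av{\Pi_k}=\bI$, and $\av{a_k\Pi_k}=B^{-1}\bU\diag(\va)\bU^*$ is a compression of $\diag(\va)$. Consequently
\begin{equation}\label{eq:kad}
\|\av{a_k\Pi_k}\|\le\|\va\|_\infty\quad(\va\in\CC^m),\qquad\av{a_k\Pi_k}^2\preceq\av{a_k^2\Pi_k}\quad(\va\in\R^m).
\end{equation}
For a function $f$ of $t$ and of the unit vector $\vu$, define
\[
Pf(\vu):=2\av{h_k(\vu)f(\vv_k)},\qquad\cL f:=\partial_tf+Pf-f .
\]
By Lemma \ref{lem:global}(iii), $P$ preserves nonnegativity, and $P1=2h_\bI=O(1)$. Finally put $q(\vu):=h_{\vu\vu^*}(\vu)$.

\subsection{The equation for the barrier function}

\begin{lemma}\label{lem:delta}
We have $\cL\delta=2\av{T_{k,k}}-\frac32Pq+O(\eta N)$. In particular, $\partial_t\delta=O(N)$.
\end{lemma}

\begin{proof}
Since $d(\tau\bI)/ds=\sum_k\Pi_k$ and $dz/ds=(1+z)^2$, Lemma \ref{lem:local} gives
\begin{equation}\label{eq:ds}
\frac{d}{ds}\,g_\vu(0)=\sum_k\bigg[A\Big(\frac{(1+z)^2}{\omega^2}-1\Big)+\frac{2A'}\omega-\frac{AE}{\omega^2}\bigg],
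\end{equation}
where $A,A',E,\omega$ depend on $k$. By \eqref{eq:local},
\[
\omega=1+z+\frac{\delta(\vv_k)}\tau+\frac E\omega=(1+z)\big(1+O(N/\tau)\big).
\]
In particular $\sum_l\lambda_l=\omega-z=O(1)$, so $E=O(1/\tau)$. Since $1/(1+z)=1-s$, the $k$-th term of \eqref{eq:ds} equals
\[
-\frac{2A\,\delta(\vv_k)}\tau+2A'-3AE+O\Big(A\Big(s+\frac N\tau\Big)\frac N\tau\Big).
\]
By \eqref{eq:local} and \eqref{eq:local2},
\[
\tau A=h_k(\vu)\big(1+O(1/\tau)\big),\qquad\tau^2A'=T_{k,k}(\vu)+O(A),\qquad\tau E=q(\vv_k)+O(1/\tau).
\]
Now $ds/dt=\tau/B$, so $\partial_t\delta=\delta+(\tau^2/B)\frac d{ds}g_\vu(0)$. Using $\av{h_k}=h_\bI=O(1)$, we obtain
\[
\partial_t\delta=\delta-P\delta+2\av{T_{k,k}}-\tfrac32Pq+O\big((s+N/\tau)N\big).
\]
The first claim follows from \eqref{eq:boot} and \eqref{eq:eta}. The second follows because $0\le T_{k,k}\le h_k$ by Lemma \ref{lem:global}(iv).
\end{proof}

\subsection{The equations for the derivatives}
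Let $J$ be the interval, possibly empty, of those $t$ for which $2b\le\tau\le r/2$. For Hermitian $\bX,\bX'$ define
\[
V_{\bX,\bX'}:=T_{\bX,\bX'}-h_\bX h_{\bX'}-\tfrac12P(h_\bX h_{\bX'}).
\]
For each $\vu$ this is a symmetric bilinear form. It is the variance mentioned in the introduction.

\begin{lemma}\label{lem:eqs}
Let $t\in J$, let $\bX$ be a fixed Hermitian matrix with $\|\bX\|=O(1)$, and put $\bY=2\av{h_\bX(\vv_k)\Pi_k}$, so that $h_\bY=Ph_\bX$. Then
\begin{enumerate}[{\rm (a)}]
\item $P1\approx1$ and $V_{\bI,\bX}\approx0$;
\item $\cL h_\bX\approx0$;
\item $\cL T_{\bX,\bX}\approx T_{\bX,\bX}+\frac32P(h_\bX^2)-2T_{\bX,\bY}$;
\item $V_{\bX,\bX}\ge-O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\partial_\bX$, $\partial_k$ and $\partial_\va$ for the derivatives of $g_\vu$ in the directions $(\bX,0)$, $(\Pi_k,0)$ and $(0,\va)$.

\emph{Step 1: derivatives in $\vc$.} At a real point of the ball of radius $1/4$, the additional assumptions of Lemma \ref{lem:local} hold. So \eqref{eq:local} gives $D_k\Phi_\vu\le0$ and
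\[
\frac{\partial\Phi_\vu}{\partial z_k}=-\big(1+O(1/\tau)\big)\frac{D_k\Phi_\vu}{(z_k+\Phi_k)^2}.
\]
On $J$ we have $s\le1/2$, $z_k=O(s)$ and $Bz/\tau=(1-b/\tau)/(1-s)$. By the chain rule and \eqref{eq:eta},
\begin{equation}\label{eq:ck}
\frac{\partial g_\vu}{\partial c_k}=\big(1+O(\eta^3)\big)\frac{\partial_kg_\vu}{B(1+c_k)^2g_k^2}.
\end{equation}
For $\va\in\R^m$ with $\|\va\|_\infty=O(1)$ consider the function
\[
\mathcal E_\va:=\partial_\va g_\vu-\av{a_k(1+c_k)^{-2}g_k^{-2}\,\partial_kg_\vu}.
\]
Since $\av{|\partial_kg_\vu|}=-\partial_\bI g_\vu=O(1)$, \eqref{eq:ck} shows that $\mathcal E_\va=O(\eta^3)$ at the real points of the ball of radius $1/4$. Moreover $\mathcal E_\va$ is holomorphic and $O(1)$ on the complex ball of radius $1/3$. Indeed, by \eqref{eq:kad}, its second term is at each point a derivative of $g_\vu$ in a direction of norm $O(1)$.

Let $\bW$ be real with $\|\bW\|\le1$, and put $\varphi(\sigma)=\mathcal E_\va(\sigma\bW)$. On $[-1/4,1/4]$ we have $\varphi=O(\eta^3)$ and $\varphi'''=O(1)$. Central differences with step $\eta/8$ give $\varphi'(0)=O(\eta^2)$ and $\varphi''(0)=O(\eta)$. Thus
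\begin{equation}\label{eq:R}
\mathcal E_\va(0)\approx0,\qquad\partial_\bW\mathcal E_\va(0)\approx0,\qquad\partial^2_\bW\mathcal E_\va(0)\approx0 .
\end{equation}

\emph{Step 2: proof of {\rm (a)}, {\rm (b)} and {\rm (c)}.} We work at the point $(\sigma\bX,0)$, and write $\equiv$ when the coefficients of $1,\sigma,\sigma^2$ agree up to $O(\eta)$. Uniformly in $k$,
\[
g_k^{-2}-1\equiv2\sigma h_\bX(\vv_k)+\sigma^2\big(3h_\bX(\vv_k)^2-2T_{\bX,\bX}(\vv_k)\big).
\]
The expansion of $\partial_kg_\vu$ begins with $-h_k+2\sigma T_{k,\bX}$. Errors that are uniform in $k$ remain $O(\eta)$ after averaging against $\partial_kg_\vu$, by \eqref{eq:kad}. So \eqref{eq:R} with $\va=\one$ gives
\begin{equation}\label{eq:S}
\begin{aligned}
\partial_\one g_\vu-\partial_\bI g_\vu&\equiv\av{(g_k^{-2}-1)\partial_kg_\vu}\\
&\equiv-\sigma Ph_\bX+\sigma^2\big(PT_{\bX,\bX}-\tfrac32P(h_\bX^2)+2T_{\bX,\bY}\big).
\end{aligned}
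\end{equation}
The homogeneity \eqref{eq:hom} gives the exact identity
\[
g_\vu+\partial_\bI g_\vu+\sigma\partial_\bX g_\vu+\partial_\one g_\vu=0 .
\]
Insert \eqref{eq:S} and compare the coefficients of $1$ and $\sigma$. This yields $2h_\bI\approx1$ and $4T_{\bI,\bX}\approx2h_\bX+Ph_\bX$, which is (a).

On $J$ we have $d\log z/dt=(1-s)^{-1}(1-b/\tau)^{-1}\approx1$. Differentiating \eqref{eq:g} in $t$, we get
\[
\partial_tg_\vu=\partial_\bI g_\vu+\sigma\partial_\bX g_\vu-\frac{d\log z}{dt}\,\partial_\one g_\vu\equiv-\sigma h_\bX+2\sigma^2T_{\bX,\bX}-(\partial_\one g_\vu-\partial_\bI g_\vu).
\]
By \eqref{eq:S}, the coefficients of $\sigma$ and $\sigma^2$ give (b) and (c).

\emph{Step 3: proof of {\rm (d)}.} Take $a_k=h_\bX(\vv_k)$ and $\bZ=\av{a_k\Pi_k}$. All derivatives below are evaluated at the origin. From $\mathcal E_\va(0)\approx0$ we get $\partial_\va g_\vu\approx-h_\bZ(\vu)$ for every $\vu$. For Hermitian $\bX'$ of norm $O(1)$, the relation $\partial_{\bX'}\mathcal E_\va(0)\approx0$ reads
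\[
\partial_{\bX'}\partial_\va g_\vu\approx2T_{\bX',\bZ}-P(h_\bX h_{\bX'}).
\]
The relation $\partial_\va\mathcal E_\va(0)\approx0$ then gives
\[
\partial_\va^2g_\vu\approx\partial_\bZ\partial_\va g_\vu+P(h_\bX^2)-P(h_\bX h_\bZ)\approx2T_{\bZ,\bZ}+P(h_\bX^2)-2P(h_\bX h_\bZ).
\]
For $\bW=(\bX-\bZ,\va)$ these formulas add up to
\[
\partial_\bW g_\vu\approx-h_\bX,\qquad\partial_\bW^2g_\vu\approx2T_{\bX,\bX}-P(h_\bX^2).
\]
Now (d) follows from Lemma \ref{lem:global}(ii).
\end{proof}

We record one consequence. Let $f=O(1)$ be differentiable in $t$. Then $Pf=2h_\bZ$ with $\bZ=\av{f(\vv_k)\Pi_k}$. Lemma \ref{lem:eqs}(b) and the product rule give
\begin{equation}\label{eq:LP}
\cL(Pf)\approx P(\partial_tf)\qquad(t\in J).
\end{equation}

\subsection{The correction terms}
We first identify the source term in Lemma \ref{lem:delta} with a variance.

\begin{lemma}\label{lem:cob}
For $t\in J$ we have $\cL\big(\delta+q+\frac12Pq\big)=2\av{V_{k,k}}+O(\eta N)$.
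\end{lemma}

\begin{proof}
Put $\kappa=2\av{h_k^2}$. Apply Lemma \ref{lem:eqs}(b) with $\bX=\vu\vu^*$, evaluate at $\vu$, and use \eqref{eq:sym}. This gives $\partial_tq\approx q-\kappa$. Together with \eqref{eq:LP}, we obtain
\[
\cL q\approx Pq-\kappa,\qquad\cL(Pq)\approx Pq-P\kappa .
\]
By Lemma \ref{lem:delta}, the left side of the claimed identity is therefore
\[
2\av{T_{k,k}}-\kappa-\tfrac12P\kappa+O(\eta N)=2\av{V_{k,k}}+O(\eta N).\qedhere
\]
\end{proof}

The next lemma is the reason why the total loss is bounded.

\begin{lemma}\label{lem:lyap}
There is a function $\Psi=O(1)$, smooth in $(t,\vu)$, such that
\[
-O(\eta)\le\av{V_{k,k}}\le\cL\Psi+O(\eta)\qquad(t\in J).
\]
\end{lemma}

\begin{proof}
Fix a Hermitian $\bX$ with $\|\bX\|\le4$, and let $\bY$ be as in Lemma \ref{lem:eqs}. By part (b) of that lemma, $\partial_t(h_\bX^2)\approx2h_\bX^2-2h_\bX h_\bY$. Hence, using \eqref{eq:LP},
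\begin{align}
\cL(h_\bX^2)&\approx h_\bX^2-2h_\bX h_\bY+P(h_\bX^2),\label{eq:h2}\\
\cL P(h_\bX^2)&\approx2P(h_\bX^2)-2P(h_\bX h_\bY).\notag
\end{align}
Combining these with Lemma \ref{lem:eqs}(c), we find
\begin{equation}\label{eq:LV}
\cL V_{\bX,\bX}\approx V_{\bX,\bX}-2V_{\bX,\bY}.
\end{equation}

Now fix $\vu$, and evaluate all functions at $\vu$. Put
\[
a_k=h_\bX(\vv_k)-h_\bX(\vu),\qquad\Gamma=2\av{a_k^2h_k},\qquad\bZ=2\av{a_k\Pi_k}=\bY-2h_\bX(\vu)\bI .
\]
By Lemma \ref{lem:eqs}(a) and \eqref{eq:h2}, we have $\cL(h_\bX^2)\approx\Gamma$ and $V_{\bX,\bY}\approx V_{\bX,\bZ}$. By Lemma \ref{lem:global}(iii), (iv) and \eqref{eq:kad},
\[
V_{\bZ,\bZ}\le T_{\bZ,\bZ}\le h_{\bZ^2}\le4\av{a_k^2h_k}=2\Gamma .
\]
Lemma \ref{lem:eqs}(d), applied to $\bX-2\bZ$, gives $4V_{\bX,\bZ}\le V_{\bX,\bX}+4V_{\bZ,\bZ}+O(\eta)$. Substituting into \eqref{eq:LV}, we get $\cL V_{\bX,\bX}\ge\frac12V_{\bX,\bX}-4\Gamma-O(\eta)$. Therefore
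\begin{equation}\label{eq:perX}
-O(\eta)\le V_{\bX,\bX}\le\cL\big(2V_{\bX,\bX}+8h_\bX^2\big)+O(\eta).
\end{equation}

It remains to sum over $k$ without accumulating the errors. Apply Theorem \ref{th:mss} to the matrices $\Pi_k/B$. It gives a partition of $[m]$ into $B$ sets $S$, each with $\|\sum_{k\in S}\Pi_k\|\le4$. Choose one of these sets uniformly at random, and let $\bX=\sum_{k\in S}\xi_k\Pi_k$ with independent uniform signs $\xi_k$. Then $\|\bX\|\le4$, the law of $\bX$ does not depend on $t$, and $\mathbb E\,V_{\bX,\bX}=\av{V_{k,k}}$. Taking expectations in \eqref{eq:perX} proves the lemma with $\Psi=\mathbb E\,(2V_{\bX,\bX}+8h_\bX^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:barrier}]
Suppose that \eqref{eq:boot} holds on $[t_0,\log r)$. Put $f=\delta+q+\frac12Pq$. Both $f$ and $f-2\Psi$ differ from $\delta$ by $O(1)$. By Lemmas \ref{lem:cob} and \ref{lem:lyap}, on $J\cap[t_0,\log r)$ we have
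\[
\cL f\ge-O(\eta N),\qquad\cL(f-2\Psi)\le O(\eta N).
\]
The function $M(t)=\max_\vu f$ is locally Lipschitz. For almost every $t$, its derivative equals $\partial_tf$ at a maximizing $\vu$. At such a point, by Lemma \ref{lem:eqs}(a),
\[
Pf-f\le(P1-1)M=O(\eta N).
\]
Hence $M'\ge-O(\eta N)$. In the same way, the derivative of $\min_\vu(f-2\Psi)$ is at most $O(\eta N)$. Let $t_1$ be the right endpoint of $J$. Integrating from $t$ to $t_1$, we get
\[
N(t)\le N(t_1)+O(1)+O\Big(\int_t^{t_1}\eta N\Big)\qquad(t\in J,\ t\ge t_0).
\]
Outside $J$ we have $\eta\ge2^{-1/6}$, so Lemma \ref{lem:delta} gives $\partial_t\delta=O(\eta N)$ there. Since $N\to1$ as $t\to\log r$, we conclude that
\[
N(t)\le O(1)+O\Big(\int_t^{\log r}\eta N\Big)\qquad(t_0\le t<\log r).
\]
By Gronwall's inequality and \eqref{eq:eta}, $N\le K$ on $[t_0,\log r)$, where $K$ is an absolute constant that does not depend on $b$ or $t_0$.

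Choose $b_0\ge4K^2$. Then $K\le\sqrt\tau/2$, so \eqref{eq:boot} holds with strict inequality at $t_0$. It also holds near $t=\log r$. By continuity it holds on the whole interval $(\log b,\log r)$, and hence $N\le K$ everywhere.
\end{proof}

\section{Proof of Theorem \ref{th:root}}\label{s:root}

We prove two estimates. The first is accurate when $r$ is comparable to $B$.

\begin{prop}\label{prop:near}
There are absolute constants $b_1$ and $C_1$ such that the following holds. Let $B\ge2$ and $r\ge B+b_1$ be integers, and let $\bG$ be the Gram matrix of unit vectors with $\sum_k\Pi_k=B\bI$. Then
\[
\minroot\chi_r[\bG]\ge\Big(1-\sqrt{B/r}\Big)\Big(1-\sqrt{B/r}-\frac{C_1}r\Big).
\]
\end{prop}

\begin{proof}
Put $b=r-B$, and let $\theta_1\le\cdots\le\theta_m$ be the roots of $\chi_r[\bG]$. By \eqref{eq:formula}, for $\tau>0$ and real $z$,
\begin{equation}\label{eq:scalar}
F(\tau\bI,z\one)=\tau^{rd-m}\detr[\bG-x\bI]=\tau^{rd-m}r^m\prod_{l=1}^m(\theta_l-x),\qquad x=-\frac{\tau z}r .
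\end{equation}
On the path of Theorem \ref{th:barrier}, we have $\Phi_k=O(1)$ and $F/F_k\ge\Phi_k\ge1/2$. So $\frac d{ds}\log F$ stays bounded as $s\to0$, and $F(b\bI,0)>0$. Since $\detr[\bG-x\bI]>0$ for $x<0$, this gives $\theta_1>0$. Letting $s\to0$ in Theorem \ref{th:barrier} and using \eqref{eq:hom}, we also get
\begin{equation}\label{eq:start}
\Phi_\vu((b-K)\bI,0)\ge1\qquad\text{for all $\vu$}.
\end{equation}

We now follow a second path. Put $w_1=\sqrt{r/B}$ and $\zeta=8w_1/b$. For $1\le w\le w_1$ let
\[
z(w)=\frac1w-1,\qquad\tau(w)=b-K-(1+2\zeta)B(w-1),\qquad x(w)=-\frac{\tau(w)z(w)}r .
\]
We have $w_1\le\sqrt{1+b}$, $Bw_1(w_1-1)\le b$ and $r-\sqrt{rB}\ge b/2$. So, if $b_1$ is large enough, then $\zeta<1/2$ and
\begin{equation}\label{eq:tau}
\tau(w)\ge r-\sqrt{rB}-K-16\ge b/4 .
\end{equation}
It suffices to prove $\theta_1>x(w_1)$, because \eqref{eq:tau} then gives the proposition with $C_1=K+16$. Suppose otherwise, and let $w_*\in(1,w_1]$ be the first point with $x(w_*)=\theta_1$.

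Let $1\le w<w_*$, and let $\bH=\tau\bI+\sigma\Pi_k$ with $-\tau<\sigma\le0$. Then
\[
\bU^*\bH^{-1}\bU+\frac zr\bI\succeq\frac1\tau(\bG-x\bI).
\]
By \eqref{eq:formula} and Lemma \ref{lem:cone}, both $F$ and $F_k$ are positive at $(\bH,z\one)$. So Lemma \ref{lem:local} applies at $(\tau\bI,z\one)$, with $\omega>0$ and all $\lambda_l\le1/\tau$. It follows that $A'\le A/\tau$ and $\omega\ge z+\Phi_k$. By \eqref{eq:local},
\begin{align*}
\frac d{dw}\Phi_\vu(\tau\bI,z\one)&=\sum_k\Big[-(1+2\zeta)D_k\Phi_\vu-\frac1{w^2}\frac{\partial\Phi_\vu}{\partial z_k}\Big]\\
&\ge\sum_kA\Big[(1+2\zeta)\Big(1-\frac2{\tau\omega}\Big)-\frac1{w^2\omega^2}\Big].
\end{align*}
Suppose that all $\Phi_k\ge1$ at some $w$. Then $\omega\ge1/w$, and by \eqref{eq:tau} each bracket in the last sum is at least $(1+2\zeta)(1-\zeta)-1>0$. These brackets are continuous in $w$ and do not depend on $\vu$. Hence every $\Phi_\vu$ is nondecreasing on one neighbourhood of $w$. Starting from \eqref{eq:start}, we conclude that $\Phi_\vu\ge1$ on $[1,w_*)$ for all $\vu$.

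On the other hand, differentiating \eqref{eq:scalar} in $\tau$ gives
\[
\frac1B\sum_k\Phi_k(\tau\bI,z\one)=\frac{rd-m}\tau+\frac zr\sum_{l=1}^m\frac1{\theta_l-x}.
\]
Since $z(w_*)<0$, the right side tends to $-\infty$ as $w\uparrow w_*$. This is a contradiction.
\end{proof}

The second estimate is accurate when $r\ge4B$. Its proof is the barrier argument of \cite{LR,XXZ}, except that the most distant root is bounded using a diagonal entry of $\bG$ instead of its spectrum.

\begin{prop}\label{prop:far}
Let $\bG$ have unit diagonal and satisfy $0\preceq\bG\preceq B\bI$, where $1<B\le r$. Then
\[
\minroot\chi_r[\bG]\ge1+\frac{B-2}r-2\sqrt{\frac{B-1}r}.
\]
\end{prop}

\begin{proof}
Let $p_0(\mathbf x)=\det[\bG+\diag(\mathbf x)]^r$ and $p_k=\partial_{x_k}^{r-1}p_{k-1}$. These polynomials are real stable. Fix $a>0$. The point $a\one$ is above the roots of $p_0$. By the convexity of $y\mapsto1/(y+a)$ on $[0,B]$,
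\[
\frac{\partial_{x_k}p_0}{p_0}(a\one)=r\,\mathbf e_k^*(\bG+a\bI)^{-1}\mathbf e_k\le r\varphi,\qquad\varphi:=\frac{a+B-1}{a(a+B)}.
\]
Put $\Delta=1/\varphi-(a+1)/r$ and $\va_k=a\one-\Delta(\mathbf e_1+\cdots+\mathbf e_k)$. We claim that $\va_k$ is above the roots of $p_k$, and that $(\partial_{x_i}p_k/p_k)(\va_k)\le r\varphi$ for $i>k$.

Assume the claim for $k-1$. Let $\xi$ be as in Lemma \ref{lem:LR} for $p_{k-1}$ and $\va_{k-1}$. As a polynomial in the variables other than $x_k$, $p_{k-1}$ has a unique monomial of highest degree, and its coefficient is a positive multiple of $(1+x_k)^r$. So the roots in $x_k$ tend to $-1$ when the other variables tend to $+\infty$. By Lemma \ref{lem:LR}(i), $\xi\ge-1$.

Write $\alpha=a-\xi\le a+1$ and $\psi=(\partial_{x_k}p_{k-1}/p_{k-1})(\va_{k-1})\le r\varphi$. The Cauchy-Schwarz inequality gives $(r-1)^2/(\psi-1/\alpha)+\alpha\ge r^2/\psi$. Hence
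\[
\frac{(r-1)^2}{r}\Big(\psi-\frac1\alpha\Big)^{-1}\ge\frac r\psi-\frac\alpha r\ge\Delta ,
\]
and Lemma \ref{lem:LR}(ii) proves the claim for $k$.

Taking $k=m$ and using \eqref{eq:diff}, we obtain
\[
\minroot\chi_r[\bG]\ge\Delta-a=\frac a{a+B-1}-\frac{a+1}r .
\]
The choice $a=\sqrt{r(B-1)}-(B-1)>0$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:root}]
Let $C=\max(b_1+2,\,16C_1+24)$. If $B=1$, then $\bG=\bI$ and the claim is trivial. So assume that $B>1$.

\emph{Case 1: $\max(\rho,8)\ge4B$.} Since $\theta(B,\rho)$ increases with $\rho$, we may replace $\rho$ by $\max(\rho,8)$. Then $\rho\ge4B$ and $r\ge\rho+4$. Put $\beta=B-1$. By Proposition \ref{prop:far} and the inequality $\rho^2/(\rho-1)\le\rho+2$,
\begin{align*}
\minroot\chi_r[\bG]-\theta(B,\rho)&\ge(1-\beta)\Big(\frac1\rho-\frac1r\Big)+2\sqrt\beta\Big(\frac{\sqrt{\rho-1}}\rho-\frac1{\sqrt r}\Big)\\
&\ge-\frac{\beta(r-\rho)}{\rho r}+\frac{\sqrt\beta\,(r-\rho-2)}{r\sqrt{\rho+2}} .
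\end{align*}
This is nonnegative, because $r-\rho-2\ge(r-\rho)/2$ and $4\beta(\rho+2)\le(\rho-4)(\rho+2)\le\rho^2$.

\emph{Case 2: $B>2$ and $\rho<4B$.} Write $\bG$ as the Gram matrix of unit vectors $\vv_k$, and put $B'=\lceil B\rceil+1\le B+2$. The matrix $B'\bI-\sum_k\vv_k\vv_k^*$ dominates $\bI$ and has integer trace. By Fillmore's theorem \cite{Fillmore}, a positive semidefinite matrix whose trace is an integer not smaller than its rank is a sum of rank-one projections. So we may add unit vectors until $\sum_k\Pi_k=B'\bI$. By Lemma \ref{lem:cone} and Proposition \ref{prop:near},
\begin{equation}\label{eq:case2}
\minroot\chi_r[\bG]\ge\Big(1-\sqrt{B'/r}\Big)\Big(1-\sqrt{B'/r}-\frac{C_1}r\Big).
\end{equation}
Since $(B-1)/\rho>1/8$,
\[
\frac{B-1}\rho-\frac{B'}r\ge\frac{(B-1)(r-\rho)-3\rho}{\rho r}\ge\frac{C/8-3}r\ge\frac{2C_1}r .
\]
Both fractions on the left are at most $1$, so $\sqrt{(B-1)/\rho}-\sqrt{B'/r}\ge C_1/r$. Hence each factor in \eqref{eq:case2} is at least $1-\sqrt{(B-1)/\rho}\ge\sqrt{\theta(B,\rho)}$.
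\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:main}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $C$ be the constant of Theorem \ref{th:root}. Write $\bX_i=\vu_i\vu_i^*$, and let $\bA=(\vu_i^*\vu_j)_{i,j}$. Then $0\preceq\bA\preceq\bI$, the diagonal entries of $\bA$ are at most $\varepsilon$, and $\|\sum_{i\in S}\bX_i\|=\|\bA(S)\|$ for every $S$.

Let $\mathbf D\succeq(1-\varepsilon)\bI$ be the diagonal part of $\bI-\bA$, and put
\[
\bG=\mathbf D^{-1/2}(\bI-\bA)\mathbf D^{-1/2},\qquad B=\frac1{1-\varepsilon}.
\]
Then $\bG$ has unit diagonal and $0\preceq\bG\preceq B\bI$. Theorem \ref{th:root} gives $\minroot\chi_r[\bG]\ge\theta(B,\rho)$. Lemma \ref{lem:inter}, applied to $-\bG$, yields a partition $S_1\cup\cdots\cup S_r=[m]$ with $\bG(S_j)\succeq\theta(B,\rho)\bI$ for all $j$. By \eqref{eq:theta},
\[
\bA(S_j)\preceq\bI-\theta(B,\rho)\,\mathbf D(S_j)\preceq\Big(1-\frac{\theta(B,\rho)}B\Big)\bI=\Lambda(\varepsilon,\rho)\,\bI .\qedhere
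\]
\end{proof}

\end{document}
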